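\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{rem}{Remark}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corol}{Corollary}

\newcommand{\dc}{\mathbb{C}}
\newcommand{\ck}{\mathcal{K}}
\newcommand{\cu}{\mathcal{U}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gP}{\mathfrak{P}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}

\title{Commuting partial differential operators and arrangements of hyperplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study commutative rings of scalar partial differential operators whose principal symbols are constant and have no common zeros. We prove that the singularities of such a ring lie on hyperplanes, and that every finite arrangement of hyperplanes occurs, already in rank one. We also find the form of the coefficients of all rings of rank one: they are finite sums of products of abelian functions of linear forms.
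\end{abstract}

\section{Introduction}

Our purpose is to describe the singularities and the coefficients of commuting scalar differential operators of any order in any number of variables.

In one variable the answer is classical (\cite{BC}, \cite{Kr}). A commutative ring of rank one is given by a curve, a point and a sheaf. Its coefficients are meromorphic on the whole line, and they come from rational functions on the generalized Jacobian of the curve.

In $n$ variables one considers commutative rings which contain $n$ operators with constant principal symbols having no common zero except the origin (\cite{Kr}, \cite{ChV}). We call them \emph{elliptic}. Those of rank one are the algebraically integrable quantum systems. Parshin and Osipov extended the Krichever map to higher dimensions (\cite{Pa}, \cite{Os}), and Kurke, Osipov and Zheglov made it bijective in dimension two by means of formal ribbons (\cite{KOZ1}). This led to a classification of commutative subrings in a \emph{completion} of the ring of differential operators (\cite{Zh1}, \cite{Zh2}).

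Much less is known about differential operators themselves. It is stressed in \cite{KOZ2} and \cite{KZ} that one does not know which spectral data produce them, and that examples are scarce. The main examples are tensor products of rings in one variable, and Calogero--Moser systems with their deformations (\cite{ChV}, \cite{CFV}, \cite{CEO}, \cite{EFMV}). They are singular along very special arrangements of hyperplanes.

We prove two general results about these rings. The first one says that, for $n\ge2$ and up to a gauge transformation,
$$
\left\{\begin{array}{c}\mbox{algebraic hypersurfaces in $\dc^n$ which}\\ \mbox{are singular loci of elliptic rings}\end{array}\right\}
=
\left\{\begin{array}{c}\mbox{finite unions of}\\ \mbox{affine hyperplanes}\end{array}\right\}.
$$
The inclusion $\subset$ holds in every rank and for analytic singularities of any type (theorem~\ref{th1}). The directions of the hyperplanes belong to a finite set of linear forms, the \emph{axes}, which is read off from the principal symbols. For the inclusion $\supset$ we construct a ring of rank one for an \emph{arbitrary} arrangement (theorem~\ref{th3}). So neither root systems nor locus equations are needed for algebraic integrability.

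The second result is an analogue of Krichever's formula (theorem~\ref{th2}). Let an elliptic ring of rank one have formal power series as coefficients. Then, after a gauge transformation, every coefficient converges, extends meromorphically to $\dc^n$, and is a finite sum of products
$$
\prod_{\mbox{\scriptsize axes }\alpha} f_\alpha(\alpha(x)),
$$
where the $f_\alpha$ are abelian functions of \emph{one} variable. This does not mean that the variables separate: we construct a ring in two variables which involves three arbitrary hyperelliptic curves along three different directions (theorem~\ref{th4}).

The closest earlier results known to us are the following. For Schr\"odinger operators the linearity of singularities goes back to Berest and Veselov \cite{BV}; see also Chalykh's survey \cite{Ch}. In that case the arrangement is subject to strong restrictions (\cite{CFV}, \cite{Ch}). Berest and Kasman \cite{BK} discussed which singular sets can occur for commutative rings. They extended Wilson's Darboux transformations \cite{Wi} to several variables and obtained rings singular along nonlinear hypersurfaces; by theorem~\ref{th1} such rings are not elliptic. Our construction in section~\ref{arr} uses their method. Its new points are a choice of transformations which can be composed along any directions, and the proof of ellipticity. The spectral module in section~\ref{group} is the usual one (\cite{Kr}, \cite{KOZ2}), and lemma~\ref{val} is related to the scaling argument of \cite[\S3]{CEO}.

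In section~\ref{ell} we define axes and prove that singularities are linear.

In section~\ref{group} we attach a commutative algebraic group to a ring of rank one. We also show that a spectral variety of irregularity zero is normalized by an affine space.

In section~\ref{coef} we obtain the formula for the coefficients.

In section~\ref{arr} we realize all finite arrangements, and in section~\ref{genus} we give the examples of higher genus.

\section{Elliptic rings and their singularities}
\label{ell}

\subsection{Definitions.}

Let $V=\dc^n$ have coordinates $x$, and let $\xi$ be the dual coordinates on $V^*$. For $v\in V$ we denote by $\partial_v$ the derivative in $x$ along $v$. For $\alpha\in V^*$ we denote by $D_\alpha$ the derivative in $\xi$ along $\alpha$, and by $\alpha^\perp\subset V$ the kernel of $\alpha$.

Let $R$ be $\dc[[x]]$, or a ring of holomorphic or meromorphic functions. The symbol of an operator $\sum c_m\partial^m\in R[\partial]$ is $\sum c_m\xi^m$. If the operator has order $d$, then the component of degree $d-k$ of its symbol is its \emph{part of level $k$}.

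\begin{defin}
A commutative $\dc$-subalgebra $B\subset R[\partial]$ is \emph{elliptic} if it contains operators $L_1,\ldots,L_n$ of positive orders $d_1,\ldots,d_n$ whose principal symbols $\sigma_1,\ldots,\sigma_n$ are constant and have no common zero except $\xi=0$.
\end{defin}

We fix the $L_i$. The map $(\sigma_1,\ldots,\sigma_n):V^*\to\dc^n$ is finite, so its Jacobi matrix $J(\xi)$ has non-zero determinant. Put $X_i=\sum_jJ_{ij}(\xi)\partial_j$; these operators act on the coefficients of symbols.

The principal symbol of an operator commuting with all $L_i$ is killed by all $X_i$, so it is constant. Hence $\gr B\subset\dc[\xi]$, the ring $\dc[\xi]$ is finite over $\gr B$, and $\gr B$ and $B$ are finitely generated domains (cf.~\cite[\S2]{KOZ2}). The \emph{rank} of $B$ is $[\dc(\xi):\Quot\gr B]$, and $\Spec B$ is the \emph{spectral variety}.

Let $a_i$ be the part of level $k\ge1$ of $L_i$. The component of degree $d_i+d_j-k-1$ in the symbol of $[L_i,L_j]$ is
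\begin{equation}\label{comm}
X_ia_j-X_ja_i+(\mbox{a differential polynomial in the coefficients of levels }<k).
\end{equation}
For $k=1$ the last term is absent. In this case the vanishing of (\ref{comm}) means that $\omega=J^{-1}a$, considered as a $1$-form in $x$, is closed for each $\xi$. We fix $\xi^0$ with $\det J(\xi^0)\ne0$. The substitution $\partial_j\mapsto\partial_j-\omega_j(\xi^0)$ is a gauge transformation, i.e. locally a conjugation by a function. It makes $B$ normalized in the following sense.

\begin{defin}
The ring $B$ is \emph{normalized} if the parts of level one of $L_1,\ldots,L_n$ vanish at $\xi=\xi^0$.
\end{defin}

Normalization creates no new singularities. So the singularities of a normalized ring are exactly those which no gauge transformation removes. They form the \emph{singular locus}.

Let $H$ be an irreducible component of the hypersurface $\det J=0$. The finite map $(\sigma_i)|_H$ is an immersion at a general point $\xi\in H$. Therefore $\Ker J(\xi)$ is a line. We denote by $\kappa(\xi)\in V^*$ a generator of this line.

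\begin{defin}
A non-zero form $\alpha\in V^*$, taken up to a scalar, is an \emph{axis} if the polynomials $D_\alpha\sigma_1,\ldots,D_\alpha\sigma_n$ have a non-constant common factor. Equivalently, $\kappa(\xi)$ is proportional to $\alpha$ along some component $H$.
\end{defin}

There are at most $\deg\det J=\sum(d_i-1)$ axes.

\subsection{Singularities lie on hyperplanes.}

\begin{lemma}\label{lin}
Let $M$ be a $\dc[\partial]$-module and $k\ge1$. Let $a_1,\ldots,a_n\in M[\xi]$ be homogeneous of degrees $d_i-k$, not all zero, with $X_ia_j=X_ja_i$. If $k=1$, assume that all $a_i(\xi^0)=0$.

Then some component $H$ of $\det J=0$ has the following property. For general $\xi\in H$ there is a non-zero $\dc$-linear combination $f\in M$ of the coefficients of the $a_i$ such that $\partial_vf=0$ for all $v\in\kappa(\xi)^\perp$.
\end{lemma}

\begin{proof}
The vector $\omega=J^{-1}a$ has components in $M\otimes\dc(\xi)$. It is non-zero and homogeneous of degree $1-k$, and $\partial_i\omega_j=\partial_j\omega_i$. If it had no poles in $\xi$, then $k=1$ and $\omega=\omega(\xi^0)=0$. So it has a pole of some order $m>0$ along a component $H=\{h=0\}$, where $h$ is irreducible.

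Put $\rho=(h^m\omega)|_H\ne0$. Then $J\rho=(h^ma)|_H=0$. Hence $\rho(\xi)=f\otimes\kappa(\xi)$ with $f\neq0$ for general $\xi\in H$. The equations $\partial_i\rho_j=\partial_j\rho_i$ say that $\partial_vf=0$ for $v\in\kappa(\xi)^\perp$.
\end{proof}

\begin{theo}\label{th1}
Let $U\subset V$ be a polydisc with respect to some local holomorphic coordinates, let $t$ be one of them, and let $Z=\{t=0\}$. Let $B$ be a normalized elliptic ring of any rank whose coefficients are holomorphic, possibly multivalued, on $U\setminus Z$. Then either all coefficients are holomorphic on $U$, or $Z$ lies in a hyperplane $\alpha(x)=\mathrm{const}$, where $\alpha$ is an axis.
\end{theo}

\begin{proof}
Let $M$ be the quotient by $\co(U)$ of the ring of holomorphic functions on the universal cover of $U\setminus Z$.

Suppose that $v\in V$ is transversal to $Z$ at some point. We claim that $\partial_v$ is injective on $M$. Let $\partial_vf\in\co(U)$. Near that point $f$ is the sum of a holomorphic function and a function constant on the lines parallel to $v$. So $f$ is holomorphic there. Hence $f$ is single-valued on $U\setminus Z$, and its Laurent coefficients of negative index in $t$ vanish on an open subset of $Z$. Therefore $f\in\co(U)$.

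Assume first that all $L_i$ are holomorphic on $U$. If some $b\in B$ is not, let $a\in M[\xi]$ be the image of its first non-holomorphic part. From $[L_i,b]=0$ we get $X_ia=0$ for all $i$. Then $\partial_va=0$ for all $v$, which contradicts the claim.

Otherwise let $k$ be the first level at which some $L_i$ is not holomorphic. By (\ref{comm}), lemma~\ref{lin} applies to the images in $M[\xi]$ of the parts of level $k$. By the claim, $\kappa(\xi)^\perp$ is tangent to $Z$ at every point, for general $\xi\in H$. So $Z$ is a piece of a hyperplane, and $\kappa(\xi)$ is proportional to its conormal for general $\xi\in H$. This conormal is an axis.
\end{proof}

\begin{corol}
Let $A$ be a simple abelian variety of dimension $n\ge2$. A normalized elliptic ring with coefficients in $\dc(A)$ has constant coefficients.
\end{corol}

\begin{proof}
A polar divisor would be a translate of an abelian subvariety of codimension one.
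\end{proof}

So Nakayashiki's matrix operators \cite{Na} on such varieties have no scalar elliptic analogues.

\section{The algebraic group of a ring of rank one}
\label{group}

In this section and the next one, $B\subset\dc[[x]][\partial]$ is a normalized elliptic ring of rank one. Let $K\subset\Quot\dc[[x]]$ be the field generated by the coefficients of its elements and all their derivatives. It is a finitely generated differential field with constants $\dc$.

\subsection{The spectral module.}

For a field $\ck\supset\dc$ we put $B_\ck=\ck\otimes_\dc B$. This is a domain, since $\gr B_\ck\subset\ck[\xi]$. Let $Q_\ck=\Quot B_\ck$. The order and the principal symbol extend multiplicatively to $Q_\ck$; we call them the degree and the symbol. If $\ck$ is a differential field, then the $\partial_i$ act on $Q_\ck$, trivially on $B$. They do not raise the degree, and they lower the degree of an element with constant symbol.

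A $\ck$-subspace of $Q_\ck$ is \emph{defined over} a subfield $\ck_1\supset\dc$ if it is spanned by elements of $Q_{\ck_1}$. By linear disjointness, the terms of its filtration by degree are then also defined over $\ck_1$. Moreover, its symbols are spanned by the symbols of its elements from $Q_{\ck_1}$.

Let $\ck$ be a differential field containing $K$. We make $\ck[\partial]$ a $B_\ck$-module by $(c\otimes b)T=cTb$. The associated graded module is $\ck[\xi]$, so this module is finitely generated and torsion free. The ring $\gr B$ contains a non-zero ideal of $\dc[\xi]$. Hence the filtrations of $B_\ck$ and $\ck[\partial]$ have the same leading growth, and the module has rank one.

Thus there is a unique embedding $\ck[\partial]\to Q_\ck$ of $B_\ck$-modules with $1\mapsto1$. It preserves degrees and symbols. Let $W$ be its image, and let $p_i\in W$ be the image of $\partial_i$. Left multiplication by $\partial_i$ becomes the operator $\nabla_i=\partial_i+p_i$ on $W$. These operators commute, so $\partial_ip_j=\partial_jp_i$. The symbol of $p_i$ is $\xi_i$.

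\begin{lemma}\label{def}
If $W$ is defined over a differential subfield $\ck_1\subset\ck$, then $K\subset\ck_1$.
\end{lemma}

\begin{proof}
Choose $\tilde p_j\in W\cap Q_{\ck_1}$ with symbol $\xi_j$. Then $p_j=\tilde p_j+c_j$ with $c_j\in\ck$. Since $\deg\partial_ip_j\le0$, the image $\nabla^m1$ of $\partial^m$ differs from $p^m$ by an element of degree at most $|m|-2$. Let $a_i$ be the part of level one of $L_i$. It follows that $L_i-\sigma_i(\tilde p)\in Q_{\ck_1}$ has degree at most $d_i-1$, and that its symbol in this degree is $a_i+\sum_jJ_{ij}c_j$.

Evaluating at $\xi^0$ we get $c_j\in\ck_1$. So the basis $\nabla^m1$ of $W$ lies in $Q_{\ck_1}$. The coefficients of an operator $b\in B$ are the coordinates of $b\in W\cap Q_{\ck_1}$ in this basis. Hence they belong to $\ck_1$.
\end{proof}

\subsection{The group.}

Let $\cu$ be a universal differential field extension of $K$, and let $\cc$ be its field of constants. The field $\cc$ is algebraically closed, and every integrable linear system over $\cu$ has a fundamental solution in $\cu$. We use the following known results.
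\begin{enumerate}
\item[(K)] Suppose that $\iota(K)\cc=K\cc$ for every differential embedding $\iota:K\to\cu$ over $\dc$, i.e. that $K$ is strongly normal. Then $K\simeq\dc(G)$ for a connected algebraic group $G$, and the $\partial_i$ become invariant vector fields on $G$ (\cite[ch.~VI]{Ko}).
\item[(G)] Two finite modules over a Noetherian local ring are isomorphic if they are isomorphic modulo every power of the maximal ideal (\cite{Gu}).
\end{enumerate}
We also use the standard fact that every ideal of $B_\cu$ stable under the $\partial_i$ is generated by its intersection with $B_\cc$. Applied to ideals of denominators, it shows that the constants of $Q_\cu$ are $Q_\cc$.

\begin{prop}\label{pgroup}
There are a connected commutative algebraic group $G$ and a linear map $u:V\to\Lie G$ such that $\exp u(V)$ is Zariski dense in $G$ and
$$
K=\{F(\exp u(x))\ :\ F\in\dc(G)\}.
$$
In particular, all coefficients converge and extend meromorphically to $V$.
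\end{prop}

\begin{proof}
We check the condition of (K). Applying $\iota$ to the coefficients gives a second realization of the filtered ring $B$ by operators over $\cu$. Let $W,p_i$ and $W',p'_i$ be the objects in $Q_\cu$ attached to the two realizations. Put
$$
I=\{f\in Q_\cu\ :\ fW\subset W'\}.
$$
This non-zero fractional ideal is stable under the commuting operators $\delta_i=\partial_i+p'_i-p_i$.

We show first that $IW=W'$. The operators $\partial_i+p_i'$ act on $W'/IW$, so its annihilator is a differential ideal. If $W'/IW\ne0$, then its support contains a maximal ideal $\gP=\gp B_\cu$, where $\gp$ is a maximal ideal of $B_\cc$.

For each $k$ the module $W/\gP^kW$ is a finite-dimensional integrable system over $\cu$. Hence it equals $\cu\otimes_\cc N_k$, where $N_k$ is the $B_\cc$-module of its horizontal sections. In the same way $W'/\gP^kW'=\cu\otimes_\cc N'_k$.

The fields $K$ and $\iota(K)$ are linearly disjoint from $\cc$ over $\dc$. So $\iota$ extends to an isomorphism $K\cc\to\iota(K)\cc$ over $\cc$. The two systems are defined over these fields, and this isomorphism takes one to the other. By uniqueness of Picard--Vessiot extensions it extends to the fields generated by their solutions. Hence $N_k\simeq N'_k$ as $B_\cc$-modules.

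By (G) we obtain $W_\gP\simeq W'_\gP$. Such an isomorphism is multiplication by an element of $I_\gP$. So $(W'/IW)_\gP=0$, a contradiction.

The elements $p_i$ and $p'_i$ have the same symbol, so the $\delta_i$ do not raise the degree. The terms of the filtration of $I\subset W'$ are finite-dimensional. Therefore $I$ is spanned by elements killed by all $\delta_i$. Let $\rho\ne0$ be one of them. The ratio of two such elements is a constant of $Q_\cu$, so $\rho^{-1}I$ is defined over $\cc$.

Hence $\rho^{-1}W'=(\rho^{-1}I)W$ is defined over $K\cc$. The lowest non-zero term of its filtration is the line $\cu\rho^{-1}$. So this line is defined over $K\cc$, and then so is $W'$. Lemma~\ref{def} gives $\iota(K)\subset K\cc$. Exchanging the two realizations, we get $K\subset\iota(K)\cc$.

By (K) we have $K=\dc(G)$, and the $\partial_v$ are commuting invariant vector fields $u(v)$. The only rational functions killed by them are constants. So the commutative subgroup $\exp u(V)$ is Zariski dense, and $G$ is commutative.

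The embedding $\dc(G)\subset\Quot\dc[[x]]$ is a point $g\in G(\Quot\dc[[x]])$ with logarithmic derivative $u$. The point $g\cdot\exp(-u(x))$ has zero logarithmic derivative, so it lies in $G(\dc)$. After a translation of $G$ we get $g=\exp u(x)$.
\end{proof}

\subsection{Spectral varieties of irregularity zero.}

\begin{prop}\label{reg}
Suppose that a smooth projective model $X$ of $\Spec B$ has $H^1(X,\co_X)=0$. Then the normalization $\tilde B$ of $B$ is a polynomial ring.
\end{prop}

\begin{proof}
Let $\ck$ be the algebraic closure of $K$. We may assume that $X$ contains the smooth locus of $\Spec\tilde B$. Since $\Pic X_\ck=\Pic X$, every divisorial ideal of $\tilde B_\ck$ has the form $\theta I_0\tilde B_\ck$, where $\theta\in Q_\ck$ and $I_0$ is a divisorial ideal of $\tilde B$.

We apply this to the divisorial hull of $W\tilde B_\ck$, which is stable under $\nabla_i$. We obtain that multiplication by $z_i=p_i+\theta^{-1}\partial_i\theta$ preserves $I_0\tilde B_\ck$. So $z_i\in\tilde B_\ck$, and the symbol of $z_i$ is $\xi_i$.

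For $f\in\tilde B$ there is a non-zero $b\in B$ with $bf^m\in B$ for all $m$. Hence the symbol of $f$ is a polynomial. Thus $\gr\tilde B_\ck=\ck[\xi]$, so $\gr\tilde B=\dc[\xi]$, and $\tilde B$ is a polynomial ring.
\end{proof}

For example, no K3, Enriques or Godeaux surface is birational to the spectral surface of an elliptic ring of rank one. This should be compared with the surfaces of general type found in \cite{KuZ} for completed operators.

\section{The coefficients of a ring of rank one}
\label{coef}

\begin{defin}
An \emph{abelian function of one variable} (possibly degenerate) is a meromorphic function $s\mapsto F(\exp(sw))$. Here $F$ is a rational function on a connected commutative algebraic group, and $s\mapsto\exp(sw)$ is a Zariski dense one-parameter subgroup.
\end{defin}

Rational functions of $s$ and $e^{s}$, elliptic functions and finite-gap potentials are of this type.

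\begin{lemma}\label{val}
Let $\nu$ be a discrete valuation of $K$ which is trivial on $\dc$. Suppose that $\varepsilon\ge0$ and $\nu(\partial_if)\ge\nu(f)-\varepsilon$ for all $f\in K$ and all $i$. Then every coefficient $c$ of level $k$ of an element of $B$ satisfies $\nu(c)\ge-\varepsilon k$.
\end{lemma}

\begin{proof}
Choose $b_1,\ldots,b_r\in B$ whose principal symbols generate $\gr B$. Let $s\ge\varepsilon$ be the smallest number such that $\nu(c)\ge-sk$ for all coefficients $c$ of the $b_j$, where $k$ is the level of $c$. Put
$$
w\Big(\sum c_m\partial^m\Big)=\min_m\big(\nu(c_m)-s|m|\big).
$$
Then $w(TT')\ge w(T)+w(T')$. So $w(b)\ge-sd$ for every $b\in B$ of order $d$. It remains to exclude the case $s>\varepsilon$.

In this case the graded ring of $K[\partial]$ with respect to $w$ is the commutative ring $(\gr_\nu K)[\xi]$. Let $\Phi=\Quot\gr_\nu K$. To an element $b\in B$ of order $d$ we assign its class in weight $-sd$. This gives a homomorphism $\varphi:\gr B\to\Phi[\xi]$ such that
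$$
\varphi(\sigma)=\sigma+\mbox{terms of lower degree}
$$
for each homogeneous $\sigma$. It is injective, so it extends to $\Quot\gr B=\dc(\xi)$.

The element $\varphi(\xi_j)$ is integral over $\Phi[\xi]$, so it is a polynomial. Its leading form is $\xi_j$. Hence $\varphi(\sigma)=\sigma(\xi+c)$ for some $c\in\Phi^n$. Since $B$ is normalized, $J(\xi^0)c=0$, i.e. $c=0$. This means that $\nu(c')>-sk$ for all coefficients $c'$ of levels $k\geq 1$ of the $b_j$, contrary to the minimality of $s$.
\end{proof}

\begin{theo}\label{th2}
Let $B\subset\dc[[x]][\partial]$ be a normalized elliptic ring of rank one, and let $\alpha_1,\ldots,\alpha_r$ be its axes.
\begin{enumerate}
\item All coefficients extend meromorphically to $V$. Their poles lie on hyperplanes $\alpha_j(x)=\mathrm{const}$, and a coefficient of level $k$ has poles of order at most $k$.
\item Every coefficient is a finite sum of products $f_1(\alpha_1(x))\cdots f_r(\alpha_r(x))$, where the $f_j$ are abelian functions of one variable. The factors $f_j(\alpha_j(x))$ can be chosen in $K$.
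\end{enumerate}
In particular, $B$ has constant coefficients if there are no axes.
\end{theo}

\begin{proof}
The first statement follows from proposition~\ref{pgroup}, theorem~\ref{th1} and lemma~\ref{val}. In the lemma we take $\varepsilon=1$, and $\nu$ is the order along a hyperplane.

We prove the second statement. We identify $K$ with $\dc(G)$. Let $H_j\subset G$ be the Zariski closure of $\exp u(\alpha_j^\perp)$, and let $N=\bigcap H_j$ (so $N=G$ if $r=0$). The main point is that $N$ is trivial.

\emph{Step 1.} Let $E\subset G$ be a prime divisor along which some coefficient has a pole. There are finitely many such divisors, since $B$ is finitely generated. The space $u(V)$ is not tangent to $E$ at a general point $g\in E$, because $\exp u(V)$ is dense.

Pulling back by $x\mapsto g\exp u(x)$, we get a normalized elliptic ring with the same principal symbols. It has a pole along a smooth hypersurface through $0$. By theorem~\ref{th1}, some $u(\alpha_j^\perp)$ is tangent to $E$ at $g$. One index $j$ serves for a Zariski dense set of points $g$. Hence $E$ is invariant under $H_j$, and therefore under $N$.

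\emph{Step 2.} Let $\co\subset K$ be the ring of functions $f$ with the following two properties: $f$ is regular outside the divisors of step~1, and $\nu(f)\ge0$ for each valuation $\nu$ as in lemma~\ref{val} with $\varepsilon=0$. This ring contains all coefficients by lemma~\ref{val}, and it is stable under $N$.

We claim that a function $f\in\co$ is invariant under every connected closed subgroup $G_1\subset G$ which preserves its polar divisor.

Let $G_0\subset G_1$ be a subgroup isomorphic to $\mathbb G_a$ or $\mathbb G_m$. We embed the torsor $G\to G/G_0$ into the associated $\mathbb P^1$-bundle. The group $G$ acts on this bundle and preserves the boundary divisors. So their valuations satisfy the condition of lemma~\ref{val} with $\varepsilon=0$. Hence $f$ has no poles on a general fibre $\mathbb P^1$, and $f$ is $G_0$-invariant.

Such subgroups $G_0$ generate the maximal connected affine subgroup of $G_1$. By Chevalley's theorem the quotient of $G_1$ by this subgroup is an abelian variety. On a general coset of $G_1$ the function $f$ is regular and descends to this abelian variety. So it is constant there, and the claim is proved.

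In particular, the identity component of $N$ fixes all coefficients. Hence it fixes $K=\dc(G)$, and $N$ is finite.

\emph{Step 3.} Let $\gamma\in N$. It acts on operators through their coefficients. Suppose that $L_i^\gamma\ne L_i$ for some $i$, and take the first level at which the two families differ. By (\ref{comm}), lemma~\ref{lin} applies with $M=K$ to the differences at this level. We obtain $0\ne f=h^\gamma-h$, where $h\in\co$, and a non-zero $\kappa\in V^*$ with $\partial_vf=0$ for $v\in\kappa^\perp$.

If $f$ has no poles on $G$, then $f$ is constant by step~2. Otherwise a polar divisor $E$ of $f$ is invariant under $\exp u(\kappa^\perp)$ and under some $H_j$. Since $E$ is not invariant under $\exp u(V)$, we have $\kappa^\perp=\alpha_j^\perp$. So $f$ is $H_j$-invariant.

In both cases $f^\gamma=f$. But the sum of the translates of $h^\gamma-h$ over the finite group generated by $\gamma$ is zero. Hence $f=0$, a contradiction. Thus $L_i^\gamma=L_i$ for all $i$.

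Now for $b\in B$ the operator $b^\gamma-b$ commutes with all $L_i$, so its principal symbol is constant. The same summation shows that $b^\gamma=b$. So $\gamma$ fixes $K$, and $\gamma=1$.

\emph{Step 4.} We have proved that $G\to\prod_jG/H_j$ is a closed embedding. Each divisor of step~1 is the preimage of a proper closed subset of some $G/H_j$. Choose non-empty affine open sets $\Omega_j\subset G/H_j$ which avoid these subsets.

Every coefficient is regular on $G\cap\prod\Omega_j$, which is a closed subvariety of the affine variety $\prod\Omega_j$. So it is the restriction of an element of $\bigotimes_j\dc[\Omega_j]$. Finally, the map $V\to G/H_j$ factors through $\alpha_j$. Hence the pull-back to $V$ of a rational function on $G/H_j$ is an abelian function of $\alpha_j(x)$.
\end{proof}

\section{Realization of arrangements}
\label{arr}

\subsection{Kernels of derivations.}

We need a criterion for the kernel of a derivation to be large.

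\begin{lemma}\label{pinch}
Let $P$ be a finitely generated $\dc$-algebra, $M$ a finite $P$-module, and $\delta:P\to M$ a $\dc$-derivation. Suppose that for every prime ideal $\gp$ the completion $\widehat P_\gp$ has a coefficient field killed by the induced derivation $\widehat P_\gp\to\widehat M_\gp$. Then $P$ is finite over $\Ker\delta$.
\end{lemma}

\begin{proof}
We use induction over all such triples $(P,M,\delta)$. The first parameter is the dimension of the support of $M$. The second one is the sum of the lengths of $M$ at the generic points of the components of maximal dimension. The case $M=0$ is trivial, and the hypothesis passes to quotients of $M$.

Let $\gp$ be one of these generic points, with residue field $k(\gp)$. Let $M'$ be the kernel of a non-zero homomorphism $M\to k(\gp)$. Put $\bar M=M/M'$, let $\bar\delta:P\to\bar M$ be the induced derivation, and let $P'=\Ker\bar\delta$.

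We show that $P$ is finite over $P'$. Since $\gp\bar M=0$, the map $\bar\delta|_\gp$ is $P$-linear and $\gp^2\subset P'$. Suppose that $\bar\delta(\gp)=0$. Then the derivation $\widehat P_\gp\to k(\gp)$ kills the maximal ideal and a coefficient field, so $P'=P$.

Otherwise the support of $\bar M/\bar\delta(\gp)$ has smaller dimension. By induction, $P$ is finite over $\bar\delta^{-1}(\bar\delta(\gp))=P'+\gp$. Since $\gp^2\subset P'$, the ring $P$ is integral, and hence finite, over $P'$. By the Artin--Tate lemma $P'$ is finitely generated.

The sequence $0\to P'\to P\to\bar M$ is an exact sequence of finite $P'$-modules. We complete it at a prime ideal $\mathfrak q'$ of $P'$ and obtain
$$
\widehat{P'}_{\mathfrak q'}=\Ker\Big(\prod_{\mathfrak q|\mathfrak q'}\widehat P_{\mathfrak q}\longrightarrow\prod_{\mathfrak q|\mathfrak q'}\widehat{\bar M}_{\mathfrak q}\Big).
$$
A derivation kills idempotents, and the left hand side is a local ring. So there is only one $\mathfrak q$ over $\mathfrak q'$. The kernel contains the coefficient field of $\widehat P_{\mathfrak q}$ given by the hypothesis.

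Thus $\Spec P\to\Spec P'$ is a bijection which preserves residue fields, and $\delta:P'\to M'$ satisfies the hypothesis. The lengths of $M'$ over $P'$ and over $P$ coincide. So induction applies, and $P'$ is finite over $\Ker\delta$.
\end{proof}

\subsection{The construction.}

\begin{theo}\label{th3}
Let $n\ge2$, and let $\Pi_1,\ldots,\Pi_N\subset V$ be any distinct affine hyperplanes. Then there is a normalized elliptic ring of rank one with rational coefficients whose singular locus is $\Pi_1\cup\ldots\cup\Pi_N$.
\end{theo}

\begin{corol}
For $n\geq2$, an algebraic hypersurface in $V$ is the singular locus of an elliptic ring if and only if it is a union of hyperplanes.
\end{corol}

\begin{proof}
The corollary follows from theorems~\ref{th1} and~\ref{th3}. We prove the theorem. Let $y_j=\alpha_j(x)-t_j$ be an equation of $\Pi_j$, and put $R=\dc[x,y_1^{-1},\ldots,y_N^{-1}]$.

\emph{Step 1.} We construct homogeneous polynomials $\Theta_1,\ldots,\Theta_N\in\dc[\xi]$. With the notation $\Delta_j=\Theta_1\cdots\Theta_j$ and $\Delta_0=1$, they will have the following properties.
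\begin{enumerate}
\item[(a)] $D_{\alpha_j}\Theta_j=\Delta_{j-1}^2$, and $\Theta_j$ is coprime to $\Delta_{j-1}$.
\item[(b)] $\Theta_j(\alpha_i)\ne0$ for all $i$.
\item[(c)] For every set $I$ of indices, the $\Theta_i$ with $i\in I$ have no common non-zero zero in the span of the $\alpha_i$ with $i\in I$.
\end{enumerate}

Suppose that $\Theta_1,\ldots,\Theta_{j-1}$ are chosen. The equation in (a) determines a homogeneous $\Theta_j$ up to adding a form of the same degree on $V^*/\dc\alpha_j$. By Euler's identity and (b) we have $\Theta_j(\alpha_j)\ne0$. So a general solution does not vanish on any given finite set of lines through $0$.

All the remaining conditions have this form. This is clear for (b). For coprimality we take one line on each component of $\Delta_{j-1}=0$. For (c), let $I=I'\cup\{j\}$ with $I'\subset\{1,\ldots,j-1\}$. The common zeros of the $\Theta_i$, $i\in I'$, in the span of $(\alpha_i)_{i\in I}$ form a cone. By induction this cone meets a subspace of codimension at most one only at $0$. So it consists of finitely many lines.

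By (a), the $\Theta_j$ are square-free and pairwise coprime. We put $\Delta=\Delta_N$.

\emph{Step 2.} We define the graded ring
$$
\Lambda=\{c\in\dc[\xi]\ :\ \Theta_j\mbox{ divides }D_{\alpha_j}c\mbox{ for all }j\}.
$$
It is the kernel of a derivation $\delta:\dc[\xi]\to\bigoplus_j\dc[\xi]/(\Theta_j)$. We check the hypothesis of lemma~\ref{pinch}.

For a prime ideal $\gp$ let $I=\{j:\Theta_j\in\gp\}$. Let $P_I$ be the ring of polynomials on the quotient of $V^*$ by the span of $(\alpha_j)_{j\in I}$. The localization of $\delta$ at $\gp$ kills $P_I$. By (c), the ring $\dc[\xi]/\gp$ is finite over $P_I$. So $P_I$ contains a lift of a transcendence basis of $k(\gp)$. By Hensel's lemma the field generated by this lift extends to a coefficient field which is algebraic over it. In characteristic zero $\delta$ kills this coefficient field.

Thus $\dc[\xi]$ is finite over $\Lambda$. So $\Lambda$ contains $n$ homogeneous elements with no common zero except $0$. Also $\Lambda\supset\Delta^2\dc[\xi]$, so $\Quot\Lambda=\dc(\xi)$.

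\emph{Step 3.} We define the operators
$$
A_j=\Theta_j(\partial)-y_j^{-1}\,\Delta_{j-1}(\partial)^2,\qquad A=A_1A_2\cdots A_N .
$$
The principal symbol of $A$ is $\Delta$. Put $e=e^{\langle\xi,x\rangle}$ and $u_j=\Delta_{j-1}^2\prod_{i>j}\Theta_i$. The polynomial $u_j$ is coprime to $\Theta_j$.

Let $\mathcal J\subset R[\partial]$ be the set of operators $T$ such that, for every $j$,
\begin{equation}\label{cond}
(D_{\alpha_j}-t_j)\,\big(u_j^{-1}\,Te\big)=0\quad\mbox{at general points of }\Theta_j(\xi)=0 .
\end{equation}
Condition (\ref{cond}) depends only on $Te$ modulo $\Theta_j^2$, and it is preserved by differential operators in $x$. So $\mathcal J$ is a left ideal. By the definition of $\Lambda$, we have $\mathcal J\,c(\partial)\subset\mathcal J$ for $c\in\Lambda$.

We show that $A\in\mathcal J$. Differential operators in $x$ preserve divisibility by a polynomial in $\xi$. So descending induction on $j$ gives
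$$
A_{j+1}\cdots A_N\,e\equiv\Theta_{j+1}\cdots\Theta_N\,e\pmod{\Delta_j^2}.
$$
Write $\Theta=\Theta_j$ and $\Theta'=D_{\alpha_j}\Theta_j=\Delta_{j-1}^2$. Modulo $\Theta^2$ we obtain
$$
u_j^{-1}A_j\cdots A_N\,e\equiv(\Theta/\Theta'-y_j^{-1})\,e .
$$
The operator $D_{\alpha_j}-t_j$ takes the right hand side to
$$
\Big(1-\frac{\Theta\, D_{\alpha_j}\Theta'}{\Theta'^2}+\frac{y_j\Theta}{\Theta'}-1\Big)e,
$$
which vanishes on $\Theta=0$. Applying $A_1\cdots A_{j-1}$, we get (\ref{cond}) for $T=A$.

We show that $\mathcal J=R[\partial]A$. Let $T\in\mathcal J$ have symbol $F$ and principal symbol $F_0$. Condition (\ref{cond}) says that $\Theta_j$ divides
$$
y_ju_jF+u_jD_{\alpha_j}F-FD_{\alpha_j}u_j .
$$
The leading form of this polynomial in $\xi$ is $y_ju_jF_0$. So $F_0$ is divisible by every $\Theta_j$, and hence by $\Delta$. Subtracting a left multiple of $A$, we lower the order of $T$, and we conclude by induction.

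\emph{Step 4.} By step~3, for each $c\in\Lambda$ there is a unique $L_c\in R[\partial]$ with
$$
A\,c(\partial)=L_c\,A .
$$
The map $c\mapsto L_c$ is a ring homomorphism, and the principal symbol of $L_c$ is the leading form of $c$. By step~2, its image is an elliptic ring of rank one. Its coefficients are regular outside the $\Pi_j$.

The part of level one of $A$ is $-\Delta\sum_j\Delta_{j-1}^2/(\Theta_jy_j)$. Let $c$ be homogeneous. Comparing levels one and two in $Ac(\partial)=L_cA$, we find that $L_c$ has no part of level one, and that its part of level two is
$$
-\sum_j\Delta_{j-1}^2\,\frac{D_{\alpha_j}c}{\Theta_j}\,\frac1{y_j^2}.
$$
So the ring is normalized. For each $j$ there is a homogeneous $c\in\Lambda$ with $D_{\alpha_j}c\ne0$, since $\Quot\Lambda=\dc(\xi)$. Hence every $\Pi_j$ lies in the singular locus.
\end{proof}

\section{Curves of higher genus}
\label{genus}

The factors in theorem~\ref{th2} can have any genus even when the axes are linearly dependent. To see this, we restrict a separable Schr\"odinger equation at one energy level to a characteristic plane.

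For $i=1,2,3$ let $H_i=\partial^2+u_i(s)$ be a finite-gap operator, holomorphic near $s=0$. Let $P_i$ be a monic operator of minimal odd order $2g_i+1$ which commutes with $H_i$. Put $B_i=\dc[H_i,P_i]$ and $\Gamma_i=\Spec B_i$. Let $\lambda_i$ be the function on $\Gamma_i$ given by $H_i$.

We fix non-zero numbers $c_1,c_2,c_3$ with $\sum c_i^2=0$. Let $V\subset\dc^3$ be the plane $\sum c_is_i=0$. The forms $\alpha_i=s_i|_V$ are pairwise non-proportional.

\begin{theo}\label{th4}
There is an elliptic ring of rank one on $V$ whose field of coefficients contains the three functions $u_i(\alpha_i(x))$. Its spectral surface is birational to the surface $\lambda_1+\lambda_2+\lambda_3=0$ in $\Gamma_1\times\Gamma_2\times\Gamma_3$.
\end{theo}

\begin{proof}
Let $\psi_i=e^{z_is_i}(1+w_i(s_i)z_i^{-1}+\ldots)$ be a formal eigenfunction of $B_i$ with $H_i\psi_i=z_i^2\psi_i$. Then $2w_i'=-u_i$. We restrict $z$ to the cone $q=\sum z_i^2=0$. The product $\Psi=\psi_1\psi_2\psi_3$ is killed by $H=\sum H_i$. It is an eigenfunction of the ring $\bar B=(B_1\otimes B_2\otimes B_3)/(H)$.

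The graded ring of $\bar B$ is
$$
S=\Big(\bigotimes_i\dc[z_i^2,z_i^{2g_i+1}]\Big)\Big/(q).
$$
It embeds in $\tilde S=\dc[z]/(q)$, because both rings are free of rank $8$ over $\dc[z_1^2,z_2^2,z_3^2]/(q)$ and the map is generically bijective. So we may identify the elements of $\bar B$ with their eigenvalues. The ring $S$ contains the ideal $\mathfrak c\tilde S$, where $\mathfrak c=(z_1z_2z_3)^{2g}$ and $g=\max g_i$.

We choose linear coordinates $x_1,x_2,t$ on $\dc^3$ such that $t=\sum c_is_i$ and the Laplacian is $\partial_t\partial_1+\partial_2^2$. Let $\xi_1,\xi_2,\tau$ be the dual coordinates. On the cone we have $\xi_1=-\xi_2^2/\tau$, and $z_i=c_i\tau+(\mbox{a linear form in }\xi)$. Hence $\xi_1z_i=q_i(\xi)$ is a quadratic form with $q_i(0,1)\neq0$. The forms $q_i$ are pairwise coprime, since two of the $z_i$ vanish together on the cone only at $0$.

We expand all functions in powers of $\xi_2/\tau$. Since $c_i\ne0$, an element of $\bar B$ of order at most $k$ becomes a series
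$$
\sum_{m\ge0,\ l+m\le k}c_{lm}\tau^l\xi_2^m .
$$
Let $B\subset\bar B$ be the subring of series with no positive powers of $\tau$. In order at most $k$ it is cut out by $k(k+1)/2$ linear conditions.

\emph{Step 1.} We compute $\gr B$. The elements of $\tilde S_k$ with no positive powers of $\tau$ are exactly the forms of degree $k$ in $\xi_1,\xi_2$. So $\gr_kB\subset S'_k$, where $S'_k=S_k\cap\dc[\xi_1,\xi_2]$.

For $k\ge12g$ the elements of $\mathfrak c\tilde S_{k-6g}$ realize arbitrary values of the $k$ coefficients of $\tau^k,\ldots,\tau\xi_2^{k-1}$. Hence $\dim S'_k=\dim S_k-k$ for such $k$. On the other hand, our count of conditions gives
$$
\sum_{j\le k}\dim\gr_jB\ \ge\ \sum_{j\le k}(\dim S_j-j).
$$
So the sums $\sum_{j\le k}\dim(S'_j/\gr_jB)$ are bounded, and $\gr_kB=S'_k$ for all large $k$.

The space $S'_k$ contains all multiples of degree $k$ of $(q_1q_2q_3)^{2g}=\xi_1^{6g}\mathfrak c$. Therefore $\Quot\gr B=\dc(\xi_1,\xi_2)$, and a common zero of $S'_k$ for large $k$ is a zero of some $q_i$.

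At the corresponding point of the cone we have $z_i=0$ and $z_j\ne0$ for $j\ne i$. For large even $k$ we can add to $z_j^k$ a multiple of $\mathfrak c$ and obtain an element of $S'_k$. This element does not vanish at that point. So $\gr B$ contains two forms with no common zero except $0$.

\emph{Step 2.} We realize $B$ by operators on $V$. Let $f\in B$ have order $k$, and represent it by an operator of order $k$ on $\dc^3$. Modulo left multiples of $H$ this operator equals
$$
T_f+\sum_{a\ge1}T^{(a)}\partial_t^a .
$$
Here $T_f$ involves only $\partial_1,\partial_2$, the operators $T^{(a)}$ involve only $\partial_2$, and all terms have order at most $k$.

We have $e^{-\langle z,s\rangle}\Psi=1+O(\tau^{-1})$, with coefficients polynomial in $\xi_2$. So neither $e^{-\langle z,s\rangle}f\Psi$ nor $e^{-\langle z,s\rangle}T_f\Psi$ contains positive powers of $\tau$. If $a$ were the largest index with $T^{(a)}\ne0$, then the coefficient of $\tau^a$ would be the non-zero symbol of $T^{(a)}$. Hence all $T^{(a)}$ vanish, and $T_f\Psi=f\Psi$.

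Now we put $t=0$ and expand in components homogeneous in $\xi$. We obtain
$$
\Psi|_V=e^{\langle\xi,x\rangle}\Big(1+\sum_iw_i(\alpha_i(x))\,r_i(\xi)+\ldots\Big),\qquad r_i=\xi_1/q_i .
$$
No non-zero differential operator on $V$ kills this series. So $f\mapsto T_f|_{t=0}$ is an injective ring homomorphism, and the principal symbol of the image of $f$ is the leading form of $f$. By step~1 its image is an elliptic ring of rank one.

\emph{Step 3.} Let $f=f_k+f_{k-1}+\ldots$ be the homogeneous expansion. From $T_f\Psi=f\Psi$ we find that the part of level one of $T_f|_{t=0}$ is $f_{k-1}$, and that its part of level two is
$$
f_{k-2}+\frac12\sum_ir_i\,(D_{\alpha_i}f_k)\,u_i(\alpha_i(x)).
$$
In particular, normalization only shifts the $\partial_j$ by constants. We take two elements $f$ with algebraically independent leading forms and invert their Jacobi matrix. This shows that the vector $\sum_ir_i\,u_i(\alpha_i(x))\,\alpha_i$ has components in $K\otimes\dc(\xi)$, where $K$ is the field of coefficients. The $r_i$ have disjoint non-empty sets of poles, so they are linearly independent. Hence $u_i(\alpha_i(x))\in K$.

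Finally, the space of elements of $B$ of order at most $k$ has dimension of order $k^2$. The vanishing of the coefficient of $\tau^0$ imposes at most $k+1$ conditions on it. So there is a non-zero $b\in B$ with only negative powers of $\tau$. For every $f\in\bar B$ we have $b^mf\in B$ for large $m$. Hence $\Quot B=\Quot\bar B$, which is the last statement.
\end{proof}

\begin{rem}
If the $\Gamma_i$ are smooth of genus at least two, then this spectral surface is of general type, because it is finite over $\Gamma_1\times\Gamma_2$.
\end{rem}

\begin{rem}
Theorem~\ref{th2} gives the form of the coefficients of all elliptic rings of rank one, but not a list of these rings. By theorem~\ref{th3}, any directions can occur together when the factors are rational. We do not know which non-degenerate abelian functions can occur together along four or more directions in the plane.
\end{rem}

\end{document}
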